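\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\OO}{\mathcal{O}}\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathbf{B}}\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Spec}{Spec}
\newtheorem{alphtheo}{Theorem}\renewcommand{\thealphtheo}{\Alph{alphtheo}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{ques}{Question}

\title[Explicit varieties with ample cotangent bundles]{Explicit varieties with ample cotangent bundles;\\ lifting lacunary equations from characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

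\begin{document}

\begin{abstract}
We write down two polynomials of degree $26$, with twenty monomials altogether, that define a smooth surface in $\PP^4$ with ample cotangent bundle. This solves the problem of finding a concrete surface of this kind. More generally, for every $n\geq2$ and every even $d\geq 20n^2$, we give explicit integer equations of degree $d$ for a smooth $n$-dimensional complete intersection in $\PP^{2n}$ with ample cotangent bundle. The codimension is optimal, and the degree bound is optimal up to a factor $20$. We also construct explicit normal crossing divisors with $n$ components in $\PP^n$ whose logarithmic cotangent bundles are almost ample. The proofs rest on reduction modulo $2$ and on an elementary height inequality over function fields.
\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Ample cotangent bundles in small codimension}
A complex projective manifold with ample cotangent bundle is Kobayashi hyperbolic, and all its subvarieties are of general type. By a theorem of Schneider~\cite{Sch92}, such a manifold of dimension $n$ cannot be embedded in $\PP^N$ unless $N\geq2n$. Debarre~\cite{Deb05} conjectured that this is the only obstruction for general complete intersections of large degree, and this is now known (\cite{BDa18,Xie18}).

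\begin{theo}[Brotbek--Darondeau, Xie]\label{theo:debarre}
The intersection of $c\geq N/2$ general hypersurfaces of sufficiently large degrees in $\PP^N$ has ample cotangent bundle.
\end{theo}

Xie's proof requires degrees at least $N^{N^2}$, which Deng~\cite{Den20} lowered to $16c^2(2N)^{2N+2c}$. Much smaller degrees suffice in larger codimension, by work of Brotbek~\cite{Bro16} for $c\geq3n-2$ and of Coskun--Riedl~\cite{CR20} for $c\geq 2n-2$. For surfaces in $\PP^4$, one has the following (\cite{Bro14}).

\begin{theo}[Brotbek]\label{theo:brotbek}
The intersection of two general hypersurfaces of degrees at least $34$ in $\PP^4$ has ample cotangent bundle.
\end{theo}

These theorems assert that a Zariski open set of equations is not empty, and they do not describe it. One can of course reach it by taking algebraically independent coefficients. Writing down actual polynomials has remained an open problem, already for surfaces in $\PP^4$. The problem is recorded by Darondeau--Rousseau~\cite[Sect.~1]{DR20}, and by Etesse~\cite[Sect.~4.5]{Ete22}, who discusses strategies for it.

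\subsection*{Almost ample logarithmic cotangent bundles}
There is a parallel problem for pairs. We write $\PP(E)$ for the scheme of rank one quotients of a coherent sheaf $E$. The \textsl{augmented base locus} $\BB_+(L)$ of a line bundle $L$ is the intersection of the stable base loci of the bundles $L^m\otimes A^{-1}$, $m\geq1$, where $A$ is any ample line bundle.

Let $D=D_1+\dots+D_c$ be a simple normal crossing divisor in $\PP^n$. For a non-empty set of indices $I$, put $D_I=\bigcap_{i\in I}D_i$. The residues give a trivial quotient of rank $|I|$ of $\Omega_{\PP^n}(\log D)|_{D_I}$, hence a subvariety
\[
\widetilde D_I\simeq D_I\times\PP^{|I|-1}\subseteq\PP(\Omega_{\PP^n}(\log D)).
\]
If $|I|<n$, then $\widetilde D_I$ is covered by curves on which the tautological bundle $\OO(1)$ has degree zero, so it lies in $\BB_+(\OO(1))$. This leads to the following notion, due to Brotbek and Deng~\cite{BDe18}.

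\begin{defi}
The bundle $\Omega_{\PP^n}(\log D)$ is \textsl{almost ample} if $\BB_+(\OO(1))$ is the union of the $\widetilde D_I$ with $0<|I|<n$.
\end{defi}

\begin{theo}[Brotbek--Deng]\label{theo:BDe}
If $D$ is the sum of $c\geq n$ general hypersurfaces of degree $d\geq(4n)^{n+2}$ in $\PP^n$, then $\Omega_{\PP^n}(\log D)$ is almost ample.
\end{theo}

They also show that the condition $c\geq n$ is necessary. Here again, the statement concerns general equations.

\subsection*{Main results}
We solve the problem in all dimensions, in both settings. We begin with surfaces. Put
\begin{equation}\label{eq:surface}
\begin{aligned}
F_1&=x_3^{26}+x_0x_1^{25}+x_0^8x_1^{17}x_2+x_0^{16}x_1^9x_3+x_0^{24}x_1x_4,\\
F_2&=x_4^{26}+x_0x_2^{25}+x_1x_2(x_0^4x_2^{20}+x_1^{16}x_2^8)\\
&\qquad+x_2x_3(x_0^8x_2^{16}+x_1^{20}x_2^4)+x_2x_4(x_0^{12}x_2^{12}+x_1^{24}).
\end{aligned}
\end{equation}

\begin{alphtheo}\label{theo:surface}
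The equations
\begin{equation}\label{eq:surfacelift}
\begin{aligned}
5F_1+2(x_0^{26}+x_1^{26}+x_2^{26}+x_3^{26}+x_4^{26})&=0,\\
5F_2+2(x_1^{26}+2x_2^{26}+3x_3^{26}+4x_4^{26})&=0
\end{aligned}
\end{equation}
define a smooth surface in $\PP^4_\C$ with ample cotangent bundle.
\end{alphtheo}

The degree $26$ is below the range of Theorem~\ref{theo:brotbek}.

In dimension $n\geq2$, all our exponents come from one formula. For integers $g\geq n$, $m\geq1$ and $1\leq t\leq n$, put
\begin{equation}\label{eq:exponents}
e_g(m,t)=2\Bigl\lceil\frac{g\,(m+n-t)}{t}\Bigr\rceil.
\end{equation}

\begin{alphtheo}\label{theo:main}
Let $n\geq2$, let $d\geq20n^2$ be even, and let $\ell>2n$ be a prime not dividing $d$. Write $e=e_{2n}$ and
\begin{equation}\label{eq:main}
F_j=x_{n+j}^{d}+\sum_{0\leq a<b\leq 2n}\ \sum_{t=1}^{j}x_a\,x_b\,x_{j-t}^{e(a+b,t)}\,x_j^{d-2-e(a+b,t)}
\qquad(1\leq j\leq n).
\end{equation}
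Then the equations
\begin{equation}\label{eq:mainlift}
\ell F_j+2\sum_{i=0}^{2n}(i+1)^{j-1}x_i^d=0\qquad(1\leq j\leq n)
\end{equation}
define a smooth $n$-fold in $\PP^{2n}_\C$ with ample cotangent bundle.
\end{alphtheo}

The diagonal terms in~\eqref{eq:surfacelift} and~\eqref{eq:mainlift} only serve to guarantee smoothness. We show that \emph{every} smooth complete intersection given by integer forms congruent to the $F_j$ modulo $2$ has ample cotangent bundle.

The quadratic growth of the degree in Theorem~\ref{theo:main} cannot be avoided.

\begin{alphtheo}\label{theo:lower}
If a smooth complete intersection of $n\geq2$ hypersurfaces of degree $d$ in $\PP^{2n}_\C$ has nef cotangent bundle, then $d>n^2$.
\end{alphtheo}

Finally, we obtain explicit pairs with the least possible number of components. Their degree is cubic in $n$, to be compared with the bound in Theorem~\ref{theo:BDe}.

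\begin{alphtheo}\label{theo:log}
Let $n\geq2$ and $d>4n^2(n+1)$, and let $\ell>2n$ be a prime not dividing $d$. For $1\leq m\leq 2n$, let $c_m\in\{1,\dots,\ell-1\}$ be the inverse of $m$ modulo $\ell$. Write $e=e_{n^2+n}$ and, for $1\leq j\leq n$,
\begin{equation}\label{eq:log}
F_j=\sum_{i=0}^n\sum_{t=1}^j x_i\,x_{j-t}^{e(i+1,t)}\,x_j^{d-1-e(i+1,t)},
\qquad
G_j=\ell F_j+2\sum_{i=0}^nc_{i+j}\,x_i^d.
\end{equation}
Then $D=\{G_1\cdots G_n=0\}$ is a simple normal crossing divisor in $\PP^n_\C$, and $\Omega_{\PP^n}(\log D)$ is almost ample.
\end{alphtheo}

The equations are combinations of high powers of the coordinates with coefficients of low degree, a shape that survives differentiation. This principle comes from~\cite{Bro16} and underlies~\cite{BDa18,Xie18,BDe18}. Linear relations between high powers whose coefficients are the Wronskians $x_a\dd x_b-x_b\dd x_a$ are used in this form, on Fermat covers, in~\cite{DR20}. Specializing to characteristic $p$, where $p$-th powers have zero differential, is a device familiar from Koll\'ar's work~\cite{Kol95}.

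What removes the genericity assumptions is a triangular choice of monomials. Along any curve, the relation $\dd F_j=0$ bounds the poles of $x_j$ in terms of those of $x_0,\dots,x_{j-1}$ and of the Wronskians, whichever of these vanish identically. We therefore never need to construct symmetric differentials or to control their common zeros by a dimension count.

\subsection*{Organization of the paper}
In \S\ref{se:reduction}, we reduce ampleness to an inequality between heights on curves in characteristic $2$.

In \S\ref{se:surface}, we check this inequality for the equations~\eqref{eq:surface} and prove Theorem~\ref{theo:surface}.

In \S\ref{se:main}, we establish a height inequality for triangular systems in any number of variables and prove Theorem~\ref{theo:main}.

In \S\ref{se:lower}, we prove Theorem~\ref{theo:lower}, using Segre classes.

In \S\ref{se:log}, we prove Theorem~\ref{theo:log}, using again the inequality of \S\ref{se:main}.

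\setcounter{alphtheo}{0}
\section{Ampleness and smoothness by reduction modulo primes}\label{se:reduction}

\subsection{Two lifting lemmas}
Ampleness will be tested modulo $2$, and smoothness modulo an odd prime. We denote by $H$ the hyperplane class of projective space, as well as its pullbacks.

\begin{lemm}\label{lemm:ample}
Let $S$ be an integral noetherian scheme, let $\mathcal Y\to\PP^N_S$ be a projective morphism, and let $\LL$ be a line bundle on $\mathcal Y$ that is relatively ample over $\PP^N_S$. Assume that there are a geometric point $s$ of $S$ and a rational number $\varepsilon>0$ such that $\LL\cdot C\geq\varepsilon\,H\cdot C$ for every integral curve $C\subseteq\mathcal Y_s$. Then $\LL$ is ample on the fibers of $\mathcal Y$ over a dense open subset of $S$.
\end{lemm}

\begin{proof}
On $\mathcal Y_s$, the class $\LL-\varepsilon H$ is nef, and $\LL+aH$ is ample for some $a>0$. Since $\LL$ is a combination of these two classes with positive coefficients, it is ample on $\mathcal Y_s$ by Kleiman's theorem~\cite{Kle66}. For a proper morphism over a noetherian base, a line bundle that is ample on one fiber is ample on all nearby fibers (\cite[Th.~4.7.1]{EGA}). No flatness is required for this.
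\end{proof}

\begin{lemm}\label{lemm:smooth}
Let $G_1,\dots,G_c\in\Z[x_0,\dots,x_N]$ be forms of degree $d$, with $c\leq N$, and let $\ell$ be a prime not dividing $d$. Assume that $G_j\equiv\sum_ia_{ji}x_i^d$ modulo $\ell$, where all $c\times c$ minors of $(a_{ji})$ are non-zero modulo $\ell$. Then the Jacobian matrix of the $G_j$ has rank $c$ at each of their common zeros in $\PP^N_\C$.
\end{lemm}

\begin{proof}
Any $c$ columns of $(a_{ji})$ are independent modulo $\ell$. Hence a common zero in characteristic $\ell$ has more than $c$ non-zero coordinates, and the matrix $(d\,a_{ji}x_i^{d-1})$ has rank $c$ there. The common zeros at which the rank is less than $c$ form a closed subset of $\PP^N_\Z$. Its image in $\Spec\Z$ is closed and does not contain $\ell$, so it does not contain the generic point.
\end{proof}

\subsection{Heights}
From now on $k=\overline{\mathbb F}_2$. Let $C$ be a smooth connected projective curve over $k$, with function field $K$. For a closed point $P\in C$, let $\nu_P=-\ord_P$ be the pole order at $P$, with $\nu_P(0)=-\infty$. For a non-zero vector $a=(a_i)$ with entries in $K$, put
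\[
\nu_P(a)=\max_i\nu_P(a_i),\qquad h(a)=\sum_{P\in C}\nu_P(a).
\]
The \textsl{height} $h(a)$ is unchanged when $a$ is multiplied by an element of $K^*$. We call $a$ \textsl{normalized} if its first non-zero entry is $1$. In that case $\nu_P(a)\geq0$ for all $P$. We shall use two standard facts.
\begin{itemize}
\item[(H1)] If $a$ is proportional to a tuple of global sections of a line bundle $M$, then $h(a)\leq\deg M$, with equality when these sections have no common zero.
\item[(H2)] If a finite sum of elements of $K$ vanishes, then for each non-zero term $y$ and each $P$ there is another term $y'$ with $\nu_P(y')\geq\nu_P(y)$.
\end{itemize}

\subsection{Curves in the projectivized cotangent sheaf}\label{sse:curves}
Let $X\subseteq\PP^N_k$ be the subscheme defined by forms $F_1,\dots,F_c$. It may be singular. A morphism $C\to\PP(\Omega_X)$ consists of a morphism $f\colon C\to X$ and a surjection from $f^*\Omega_X$ onto a line bundle $L$, which is the pullback of the tautological bundle. Put
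\[
\delta=\deg f^*H,\qquad\sigma=\deg L+2\delta.
\]
By the Euler sequence, these data are described at the generic point of $C$ by two linearly independent vectors $x,\xi\in K^{N+1}$ such that
\[
F_j(x)=0,\qquad \dd F_j(x;\xi):=\sum_i\frac{\partial F_j}{\partial x_i}(x)\,\xi_i=0\qquad(1\leq j\leq c).
\]
Consider the Wronskians
\[
w_{ab}=x_a\xi_b-x_b\xi_a.
\]
The forms $x_a\dd x_b-x_b\dd x_a$ generate $\Omega_{\PP^N}(2)$. Hence $\sigma\geq0$, and the vector $(w_{ab})$ is proportional to a tuple of sections of $L\otimes f^*\OO(2)$. By (H1),
\begin{equation}\label{eq:wronskian}
h(p)\leq\sigma
\end{equation}
for every non-zero vector $p$ whose entries are $k$-linear combinations of the $w_{ab}$.

The characteristic enters through one identity. For any form $A$,
\begin{equation}\label{eq:char2}
\dd(x_ax_bA^2)(x;\xi)=w_{ab}\,A(x)^2.
\end{equation}

\section{An explicit surface in $\PP^4$}\label{se:surface}

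We first treat surfaces, where the argument can be followed on the printed equations.

\begin{alphtheo}
The equations~\eqref{eq:surfacelift} define a smooth surface in $\PP^4_\C$ with ample cotangent bundle.
\end{alphtheo}

We need the usual bound for the roots of a polynomial.

\begin{lemm}\label{lemm:root}
Let $a=(a_0,\dots,a_r)$ be a non-zero vector over $K$. If $y\in K^*$ satisfies $\sum_ma_my^{-m}=0$, then $h(1,y)\leq h(a)$.
\end{lemm}

\begin{proof}
Normalize $a$, and let $m_0$ be the index of its first non-zero entry. If $\nu_P(y)>0$, then (H2) gives $m>m_0$ with $(m-m_0)\nu_P(y)\leq\nu_P(a_m)$. Thus $\max(0,\nu_P(y))\leq\nu_P(a)$ for all $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:surface}]
Smoothness follows from Lemma~\ref{lemm:smooth} with $\ell=5$. Let $\mathcal X\subseteq\PP^4_\Z$ be defined by~\eqref{eq:surfacelift}. Its fiber over $k$ is $X=\{F_1=F_2=0\}$. We claim that every morphism $C\to\PP(\Omega_X)$ satisfies, in the notation of \S\ref{sse:curves},
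\begin{equation}\label{eq:claim}
\delta\leq\tfrac{11}{24}\,\sigma.
\end{equation}
This amounts to $\deg L\geq\frac2{11}\delta$. The formation of $\PP(\Omega_{\mathcal X/\Z})$ commutes with base change, so the theorem will follow from Lemma~\ref{lemm:ample} with $S=\Spec\Z$.

The coordinates $x_0,x_1,x_2$ have no common zero on $X$. Hence $\delta=h(x_0,x_1,x_2)$. Put
\[
p=(p_0,\dots,p_3)=(w_{10},w_{12},w_{13},w_{14}),\qquad
q=(q_0,\dots,q_3)=(w_{20},w_{21},w_{23},w_{24}).
\]
If $x_1\neq0$, then $p\neq0$, since otherwise $\xi=(\xi_1/x_1)x$. By~\eqref{eq:char2}, the equation $\dd F_1=0$ then reads
\begin{equation}\label{eq:row1}
\sum_{m=0}^3p_m\,(x_0/x_1)^{8m}=0.
\end{equation}
Likewise, if $x_2\neq0$, then $q\neq0$ and
\begin{equation}\label{eq:row2}
q_0+\sum_{m=1}^3q_m\bigl((x_0/x_2)^{4m}+(x_1/x_2)^{12+4m}\bigr)=0.
\end{equation}
When they are non-zero, $p$ and $q$ have height at most $\sigma$, by~\eqref{eq:wronskian}.

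\begin{enumerate}
\item Assume that $x_0=0$. If $x_1x_2=0$, then $\delta=0$. Otherwise, Lemma~\ref{lemm:root} applies to~\eqref{eq:row2} with $y=(x_2/x_1)^4$, and gives $4\delta\leq\sigma$.

\item Assume that $x_0\neq0$, and rescale so that $x_0=1$. Put $\alpha_P=\max(0,\nu_P(x_1))$. Then
\[
\sum_P\alpha_P\leq\sigma/8.
\]
This is clear if $x_1=0$, and otherwise follows from Lemma~\ref{lemm:root} applied to~\eqref{eq:row1} with $y=x_1^8$. It proves~\eqref{eq:claim} when $x_2=0$.

\item Assume finally that $x_0=1$ and $x_2\neq0$. Normalize $q$, and let $m_0$ be the index of its first non-zero entry. We show that for every $P$,
\begin{equation}\label{eq:local}
\nu_P(1,x_1,x_2)\leq\tfrac14\,\nu_P(q)+\bigl(1+\tfrac{m_0}3\bigr)\alpha_P.
\end{equation}
The right-hand side is at least $\alpha_P$, so it suffices to bound $\beta=\nu_P(x_2)$ when $\beta>0$. Apply (H2) to the term $x_2^{-4m_0}$ of~\eqref{eq:row2}. If the other term is $q_mx_2^{-4m}$ with $m>m_0$, then $4\beta\leq\nu_P(q)$. If it is $q_m(x_1/x_2)^{12+4m}$ with $m\geq m_0$, then
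\[
(12+4m-4m_0)\,\beta\leq\nu_P(q)+(12+4m)\,\alpha_P,
\]
so that $\beta\leq\frac1{12}\nu_P(q)+(1+\frac{m_0}3)\alpha_P$. This proves~\eqref{eq:local}.

Now sum over $P$. If $m_0\leq2$, we get $\delta\leq\frac14\sigma+\frac5{24}\sigma=\frac{11}{24}\sigma$. If $m_0=3$, then $q=(0,0,0,1)$ has height zero, and we get $\delta\leq\frac14\sigma$.
\end{enumerate}
Thus~\eqref{eq:claim} holds in all cases.
\end{proof}

\section{Explicit complete intersections in all dimensions}\label{se:main}

In this section we prove the main result.

\begin{alphtheo}
Let $n\geq2$, let $d\geq20n^2$ be even, and let $\ell>2n$ be a prime not dividing $d$. The equations~\eqref{eq:mainlift} define a smooth $n$-fold in $\PP^{2n}_\C$ with ample cotangent bundle.
\end{alphtheo}

\subsection{Triangular lacunary systems}
In~\eqref{eq:local}, passing from $x_1$ to $x_2$ multiplies the bound by a constant greater than $1$. Repeating this $n$ times would lead to exponential degrees. The exponents~\eqref{eq:exponents} decrease roughly like $1/t$, which makes the successive losses telescope.

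\begin{lemm}\label{lemm:exponents}
The number $e_g(m,t)$ is a positive even integer, at most $2g(m+n-1)$. If $m\geq m_0$, $t\leq t_0$ and $(m,t)\neq(m_0,t_0)$, then
\[
t\,e_g(m,t)\geq t_0\,e_g(m_0,t_0)+2(g-n+1).
\]
\end{lemm}

\begin{proof}
The first assertion is clear. For the second, we have
\[
2g(m+n-t)\leq t\,e_g(m,t)\leq2g(m+n-t)+2(n-1)
\]
for all $(m,t)$, and the assumptions give $m-t\geq m_0-t_0+1$.
\end{proof}

\begin{prop}\label{prop:height}
Let $g\geq n$, let $u=(u_0,\dots,u_n)\in K^{n+1}$ be non-zero, and let $\mathcal S$ be a finite set of non-zero vectors in $K^r$. Assume that for every $j\in\{1,\dots,n\}$ with $u_j\neq0$, there is $p=(p_1,\dots,p_r)\in\mathcal S$ such that
\begin{equation}\label{eq:triangular}
\sum_{m=1}^r\sum_{t=1}^jp_m\Bigl(\frac{u_{j-t}}{u_j}\Bigr)^{e_g(m,t)}=0.
\end{equation}
Then
\[
2(g-n+1)\,h(u)\leq n\sum_{p\in\mathcal S}h(p).
\]
\end{prop}

\begin{proof}
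Write $\gamma=2(g-n+1)$. Normalize $u$ and all the vectors of $\mathcal S$. Let $s$ be the index of the first non-zero entry of $u$, so that $u_s=1$. Fix $P\in C$, and let $\Lambda\geq0$ be the smallest non-negative number such that
\[
\nu_P(u_j)\leq(j-s)\Lambda\qquad(s\leq j\leq n).
\]
Then $\nu_P(u)\leq n\Lambda$. It suffices to prove that $\gamma\Lambda\leq\sum_{p\in\mathcal S}\nu_P(p)$, and then to sum over $P$. All the $\nu_P(p)$ are non-negative, so we may assume that $\Lambda>0$.

Choose $j>s$ with $\nu_P(u_j)=(j-s)\Lambda$, and put $t_0=j-s$. Then $u_j\neq0$, and
\[
\nu_P(u_{j-t}/u_j)\leq-t\Lambda\qquad(1\leq t\leq t_0),
\]
with equality for $t=t_0$. For $t_0<t\leq j$ we have $u_{j-t}=0$.

Let $p\in\mathcal S$ satisfy~\eqref{eq:triangular} for this $j$, and let $m_0$ be the index of its first non-zero entry. The term of~\eqref{eq:triangular} with index $(m_0,t_0)$ has pole order exactly $-t_0e_g(m_0,t_0)\Lambda$. The exponents are positive, so every other non-zero term has an index $(m,t)$ with $m\geq m_0$ and $t\leq t_0$. By Lemma~\ref{lemm:exponents}, its pole order is at most
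\[
\nu_P(p)-t\,e_g(m,t)\Lambda\leq\nu_P(p)-\gamma\Lambda-t_0e_g(m_0,t_0)\Lambda.
\]
Hence (H2) gives $\gamma\Lambda\leq\nu_P(p)$, as required.
\end{proof}

\subsection{Sums of Wronskians}
Proposition~\ref{prop:height} is strongest when one vector $p$ serves for all the equations. The following classical property of Pl\"ucker coordinates provides such a vector with few entries.

\begin{lemm}\label{lemm:plucker}
If $x,\xi\in K^{N+1}$ are linearly independent, then the $2N-1$ sums
\[
\omega_m=\sum_{\substack{0\leq a<b\leq N\\a+b=m}}w_{ab}\qquad(1\leq m\leq2N-1)
\]
are not all zero.
\end{lemm}

\begin{proof}
Changing the basis of the plane spanned by $x$ and $\xi$ multiplies all the $w_{ab}$ by the same non-zero scalar. We may thus assume that the first non-zero entries of $x$ and $\xi$ have indices $a_0<b_0$. For $a<b$, the Wronskian $w_{ab}$ then vanishes unless $a\geq a_0$ and $b\geq b_0$. Therefore $\omega_{a_0+b_0}=x_{a_0}\xi_{b_0}\neq0$.
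\end{proof}

\subsection{Ampleness}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
For $m\leq4n-1$, Lemma~\ref{lemm:exponents} gives $e(m,t)\leq4n(5n-2)\leq d-2$. Thus the $F_j$ in~\eqref{eq:main} are forms of degree $d$. The integers $1,\dots,2n+1$ are distinct modulo $\ell$, so smoothness follows from Lemma~\ref{lemm:smooth} and the Vandermonde determinant.

Let $\mathcal X\subseteq\PP^{2n}_\Z$ be defined by~\eqref{eq:mainlift}. Since $\ell$ is odd, its fiber over $k$ is $X=\{F_1=\dots=F_n=0\}$. Consider a morphism $C\to\PP(\Omega_X)$, with the notation of \S\ref{sse:curves}.

On the linear space $x_0=\dots=x_n=0$, the form $F_j$ restricts to $x_{n+j}^d$. Hence $x_0,\dots,x_n$ have no common zero on $X$. By (H1), the vector $u=(x_0,\dots,x_n)$ has height $\delta$.

The integers $d$, $e(m,t)$ and $d-2-e(m,t)$ are all even. By~\eqref{eq:char2}, the equation $\dd F_j(x;\xi)=0$ reads
\[
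\sum_{m=1}^{4n-1}\sum_{t=1}^j\omega_m\,x_{j-t}^{e(m,t)}\,x_j^{d-2-e(m,t)}=0.
\]
When $x_j\neq0$, dividing by $x_j^{d-2}$ gives~\eqref{eq:triangular} with $p=\omega=(\omega_1,\dots,\omega_{4n-1})$. This vector is non-zero by Lemma~\ref{lemm:plucker}, and $h(\omega)\leq\sigma$ by~\eqref{eq:wronskian}. Proposition~\ref{prop:height}, with $g=2n$ and $\mathcal S=\{\omega\}$, yields
\[
(2n+2)\,\delta\leq n\sigma=n\deg L+2n\delta.
\]
Thus $\deg L\geq\frac2n\delta$. We conclude by Lemma~\ref{lemm:ample}, applied to $\PP(\Omega_{\mathcal X/\Z})$ over $S=\Spec\Z$.
\end{proof}

\begin{rema}\label{rema:general}
The proofs of ampleness in Theorems~\ref{theo:surface} and~\ref{theo:main} use only the reductions of the equations modulo $2$. They therefore apply to every smooth complete intersection with the same reductions. In Theorem~\ref{theo:main}, the $F_j$ may also be given different even degrees $d_j\geq20n^2$. Taking for $S$ in Lemma~\ref{lemm:ample} the affine space over $\Z$ of all equations of these degrees, one sees that the general complete intersection of this multidegree in $\PP^{2n}_\C$ has ample cotangent bundle.
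\end{rema}

Our reductions modulo $2$ are singular, and we do not know at which primes of good reduction the cotangent bundle stays ample.

\begin{ques}
Is there, over every finite field and for every $n$, a smooth $n$-fold in $\PP^{2n}$ with ample cotangent bundle?
\end{ques}

\section{An obstruction in low degree}\label{se:lower}

We now show that the degree bound in Theorem~\ref{theo:main} has the right order of magnitude. We use the Segre classes of complete intersections, whose positivity in large degree was studied in~\cite{Bro14}.

\begin{alphtheo}
If a smooth complete intersection $X$ of $n\geq2$ hypersurfaces of degree $d$ in $\PP^{2n}_\C$ has nef cotangent bundle, then $d>n^2$.
\end{alphtheo}

\begin{proof}
Let $\zeta$ be the tautological class of $\PP(\Omega_X)$. Since $\zeta$ and $H$ are nef, the numbers $s_i=(\zeta^{n-1+i}\cdot H^{n-i})/d^n$ are non-negative for $0\leq i\leq n$. They are the coefficients of $c(T_X)^{-1}$ as a polynomial in $H$, so that
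\[
(1+z)^{2n+1}\sum_{i=0}^ns_iz^i\equiv(1+dz)^n\pmod{z^{n+1}}.
\]
Comparing the coefficients of $z^{n-1}$ shows that the non-negative numbers
\[
\pi_i=\binom{2n+1}{i-1}\frac{s_{n-i}}{n\,d^{n-1}}\qquad(1\leq i\leq n)
\]
have sum $1$. Comparing the coefficients of $z^n$ and of $z^{n-2}$, and using $s_n\geq0$, we get
\[
\sum_{i=1}^n\pi_i\,\frac{2n+2-i}{i}\leq\frac dn,
\qquad
\sum_{i=1}^n\pi_i\,\frac{i-1}{2n+3-i}=\frac{n-1}{2d}.
\]
Both fractions are convex functions of $i\in[1,n]$. With $\kappa=\sum_ii\,\pi_i\in[1,n]$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\frac{2n+2-\kappa}{\kappa}\leq\frac dn,
\qquad
\frac{\kappa-1}{2n+3-\kappa}\leq\frac{n-1}{2d}.
\end{equation}
Multiplying these inequalities, we obtain
\[
\frac{\kappa-1}{\kappa}\cdot\frac{2n+2-\kappa}{2n+3-\kappa}\leq\frac{n-1}{2n}.
\]
The second factor on the left is at least $\frac{n+2}{n+3}>\frac{n-1}n$. Hence $\frac{\kappa-1}\kappa<\frac12$, that is, $\kappa<2$. The first inequality in~\eqref{eq:jensen} now gives $d/n>n$.
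\end{proof}

\section{Explicit pairs with almost ample logarithmic cotangent bundle}\label{se:log}

It remains to treat the logarithmic case.

\begin{alphtheo}
Let $n\geq2$ and $d>4n^2(n+1)$, and let $\ell>2n$ be a prime not dividing $d$. Let $D_j\subseteq\PP^n_\C$ be the zero divisor of the form $G_j$ in~\eqref{eq:log}. Then $D=D_1+\dots+D_n$ has simple normal crossings, and $\Omega_{\PP^n}(\log D)$ is almost ample.
\end{alphtheo}

By Lemma~\ref{lemm:exponents}, the exponents in~\eqref{eq:log} satisfy $e(i+1,t)\leq4n^2(n+1)\leq d-1$, so the $G_j$ are forms of degree $d$. Modulo $\ell$, the matrix $(c_{i+j})$ is a Cauchy matrix, and all its minors are non-zero. Lemma~\ref{lemm:smooth}, applied to every subfamily of the $G_j$, shows that $D$ has simple normal crossings.

Lemma~\ref{lemm:ample} lifts ampleness, and says nothing about almost ampleness. We therefore first prove that an auxiliary line bundle is ample.

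\subsection{A fiber product}

\begin{prop}\label{prop:product}
The line bundle $\OO(1,\dots,1)$ is ample on
\[
Y=\PP(\Omega_{\PP^n}(\log D_1))\times_{\PP^n}\dots\times_{\PP^n}\PP(\Omega_{\PP^n}(\log D_n)).
\]
\end{prop}

\begin{proof}
\begin{enumerate}
\item We construct a model of $Y$ over $\Z$. Let $\mathcal V$ be the vector bundle on $\PP^n_\Z$ defined as the kernel of the surjection
\[
(x_0,\dots,x_n,d)\colon\OO(-1)^{\oplus(n+1)}\oplus\OO\longrightarrow\OO.
\]
By the Koszul complex, $\mathcal V$ is a quotient of a sum of copies of $\OO(-2)$ and $\OO(-1)$. Hence $\mathcal V(2)$ is globally generated. By Euler's identity, the vector $(\partial_0G_j,\dots,\partial_nG_j,-G_j)$ defines a map $\OO(-d)\to\mathcal V$. Let $\mathcal E_j$ be its cokernel.

Over $\C$, this map vanishes nowhere because $D_j$ is smooth, so $\mathcal E_j$ is locally free of rank $n$. The rule $(a_0,\dots,a_n,b)\mapsto\sum a_i\dd x_i+b\,\dd G_j/G_j$ induces a surjection of $\mathcal E_j$ onto $\Omega_{\PP^n}(\log D_j)$, which is therefore an isomorphism. Thus the fiber product $\mathcal Y$ of the $\PP(\mathcal E_j)$ over $\PP^n_\Z$ is a model of $Y$. The bundle $\OO(1,\dots,1)$ on $\mathcal Y$ is relatively ample over $\PP^n_\Z$.

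\item A morphism $C\to\mathcal Y_k$ consists of $f\colon C\to\PP^n_k$ and of line bundle quotients $L_j$ of the $f^*\mathcal E_j$. Let $x\in K^{n+1}$ represent $f$, and put $\delta=h(x)=\deg f^*H$. Since $\mathcal V(2)$ is globally generated, $\deg L_j+2\delta\geq0$ for every $j$.

Fix $j\geq1$ with $x_j\neq0$. At the generic point of $C$, the quotient $L_j$ is given by a vector $(\xi,\tau)\in K^{n+1}\times K$, not proportional to $(x,d)$, such that $\dd F_j(x;\xi)=\tau F_j(x)$. Put
\[
p^{(j)}_{i+1}=x_j\xi_i+(d-1)\,x_i\xi_j-\tau\,x_ix_j\qquad(0\leq i\leq n).
\]
Since the exponents $e(m,t)$ are even,
\[
0=\dd F_j(x;\xi)-\tau F_j(x)=x_j^{d-2}\sum_{m=1}^{n+1}\sum_{t=1}^jp^{(j)}_m\Bigl(\frac{x_{j-t}}{x_j}\Bigr)^{e(m,t)}.
\]
The vector $p^{(j)}$ is non-zero. Indeed, its vanishing would give first $\xi=\lambda x$ for some $\lambda\in K$, and then $\tau=d\lambda$.

Each entry of $p^{(j)}$ is a linear form in $(\xi,\tau)$ that vanishes at $(x,d)$, in which the $\xi_i$ have linear coefficients and $\tau$ has a quadratic coefficient. It is thus the image of a global section of $\mathcal V(2)$. By (H1), $h(p^{(j)})\leq\deg L_j+2\delta$.

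\item Apply Proposition~\ref{prop:height} with $u=x$, $g=n^2+n$ and $\mathcal S=\{p^{(j)}:j\geq1,\ x_j\neq0\}$. We obtain
\[
(2n^2+2)\,\delta\leq n\sum_{j=1}^n(\deg L_j+2\delta),
\]
that is, $\sum_j\deg L_j\geq\frac2n\delta$. Lemma~\ref{lemm:ample} concludes the proof.\qedhere
\end{enumerate}
\end{proof}

\subsection{The augmented base locus}

\begin{proof}[Proof of Theorem~\ref{theo:log}]
We saw in the introduction that the $\widetilde D_I$ with $0<|I|<n$ lie in $\BB_+(\OO(1))$. Conversely, consider a point of $\PP(\Omega_{\PP^n}(\log D))$ outside their union. It is given by a point $x\in\PP^n$ and a non-zero linear form $\theta$ on the fiber of $\Omega_{\PP^n}(\log D)$ at $x$. Let $\theta_j$ be the induced linear form on the fiber of $\Omega_{\PP^n}(\log D_j)$.

We claim that no $\theta_j$ is zero. If $\theta_j=0$, then $\theta$ kills the regular forms, so it is a linear combination of the residues along the components of $D$ through $x$. It also kills the logarithmic differential of a local equation of $D_j$, so the residue along $D_j$ does not occur. Then $(x,\theta)$ lies in $\widetilde D_I$ for some non-empty $I$ with $j\notin I$, which we have excluded.

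The $\theta_j$ thus define a point $y\in Y$. Choose $a$ such that $A=\OO(1)\otimes\OO(aH)$ is ample on $\PP(\Omega_{\PP^n}(\log D))$. By Proposition~\ref{prop:product}, for large $m$ there is a section of $\OO(m,\dots,m)\otimes\OO(-aH)$ on $Y$ that does not vanish at $y$. Consider its image under the multiplication map
\[
H^0\Bigl(\PP^n,\bigotimes_{j=1}^nS^m\Omega_{\PP^n}(\log D_j)\otimes\OO(-a)\Bigr)
\longrightarrow
H^0\bigl(\PP^n,S^{mn}\Omega_{\PP^n}(\log D)\otimes\OO(-a)\bigr).
\]
This image is a section of $\OO(mn+1)\otimes A^{-1}$, and its value at $(x,\theta)$ is the value of the original section at $y$. Hence $(x,\theta)\notin\BB_+(\OO(1))$.
\end{proof}

\begin{rema}
As in Remark~\ref{rema:general}, Proposition~\ref{prop:product} also holds for $n$ general hypersurfaces of degree $d>4n^2(n+1)$. For $c=n$, this replaces the bound $(4n)^{n+2}$ of Theorem~\ref{theo:BDe} by a cubic one.
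\end{rema}

\begin{thebibliography}{BDa18}

\bibitem[Bro14]{Bro14} D.~Brotbek, \emph{Hyperbolicity related problems for complete intersection varieties}, Compos. Math. \textbf{150} (2014).

\bibitem[Bro16]{Bro16} D.~Brotbek, \emph{Symmetric differential forms on complete intersection varieties and applications}, Math. Ann. \textbf{366} (2016).

\bibitem[BDa18]{BDa18} D.~Brotbek and L.~Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. \textbf{212} (2018).

\bibitem[BDe18]{BDe18} D.~Brotbek and Y.~Deng, \emph{On the positivity of the logarithmic cotangent bundle}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem[CR20]{CR20} I.~Coskun and E.~Riedl, \emph{Effective bounds on ampleness of cotangent bundles}, Bull. Lond. Math. Soc. \textbf{52} (2020).

\bibitem[DR20]{DR20} L.~Darondeau and E.~Rousseau, \emph{Quasi-positive orbifold cotangent bundles; pushing further an example by Junjiro Noguchi}, arXiv:2006.13515.

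\bibitem[Deb05]{Deb05} O.~Debarre, \emph{Varieties with ample cotangent bundle}, Compos. Math. \textbf{141} (2005).

\bibitem[Den20]{Den20} Y.~Deng, \emph{On the Diverio--Trapani conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem[Ete22]{Ete22} A.~Etesse, \emph{Cohomology of twisted symmetric powers of cotangent bundles of smooth complete intersections}, arXiv:2211.08955.

\bibitem[Kle66]{Kle66} S.~Kleiman, \emph{Toward a numerical theory of ampleness}, Ann. of Math. \textbf{84} (1966).

\bibitem[Kol95]{Kol95} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem[Sch92]{Sch92} M.~Schneider, \emph{Symmetric differential forms as embedding obstructions and vanishing theorems}, J. Algebraic Geom. \textbf{1} (1992).

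\bibitem[Xie18]{Xie18} S.-Y.~Xie, \emph{On the ampleness of the cotangent bundles of complete intersections}, Invent. Math. \textbf{212} (2018).

\end{thebibliography}
\end{document}
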